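\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\les}{\lesssim}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
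\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fj}{\mathfrak j}
\newcommand{\ba}{\mathbf a}
\newcommand{\bA}{\mathbf A}
\newcommand{\wt}{\widetilde}
\newcommand{\bra}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Maxwell-Dirac system]{The failure of soliton resolution for the Maxwell-Dirac system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that soliton resolution fails for the $(1+3)$ dimensional massive Maxwell-Dirac system, whatever phase correction is allowed in the radiation term. For any $0<Q_0<Q$ we construct a smooth forward global solution of charge $Q$ whose spinor is Schwartz at each time and decays at the exact rate $\sqrt{2/3}\,t^{-1}$. The charge $Q_0$ stays evenly spread over a ball of radius proportional to $t^{2/3}$, so it is neither bound nor radiated. The data can be arbitrarily small in any fixed Sobolev norm. The proof combines an expansion to all orders around a self-attracting dust with an energy estimate for the linearized system, in which low and high frequencies are treated in different gauges.
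\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Maxwell-Dirac system}
We study the long time behavior of the system
\begin{align}\label{md}
\left\{\begin{aligned}
i\al^\mu(\p_\mu-iA_\mu)\psi&=\beta\psi,\\
\p^\nu F_{\mu\nu}&=\bra{\psi,\al_\mu\psi}
\end{aligned}\right.\tag{MD}
\end{align}
for a $\C^4$-valued spinor $\psi$ and a real potential $A=(A_0,\bA)$ on $\R^{1+3}$. Here $F_{\mu\nu}=\p_\mu A_\nu-\p_\nu A_\mu$, the metric is ${\rm diag}(-1,1,1,1)$, and $\bra{\phi,\psi}=\phi^\dagger\psi$. The matrix $\al^0$ is the identity, and $\al^1,\al^2,\al^3,\beta$ are anticommuting Hermitian matrices with square one. The mass has been scaled to one.

With $E=\nabla A_0-\p_t\bA$ and $B=\curl\bA$, the second equation reads
\[
\dv E=|\psi|^2,\qquad \p_tE-\curl B=-\bra{\psi,\al\psi}.
\]
The charge $\|\psi(t)\|_{L^2}^2$ is conserved, and $(\psi,A)\mapsto(e^{i\vartheta}\psi,A+d\vartheta)$ maps solutions to solutions. In the Lorenz gauge $\p^\mu A_\mu=0$ the potential solves
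\[
(\p_t^2-\Delta)A_0=-|\psi|^2,\qquad(\p_t^2-\Delta)\bA=\bra{\psi,\al\psi}.
\]

\subsection{Previous works}
The local theory goes back to Gross \cite{gross} and was brought to almost optimal regularity in \cite{dfs}. Global solutions for small localized data were obtained by Georgiev \cite{geo}, Flato-Simon-Taflin \cite{fst} and Psarelli \cite{psa}. The asymptotics of such solutions are described in \cite{fst}, by Herr-Ifrim-Spitz \cite{his}, and by Cho-Lee \cite{cl}, whose paper is our starting point. If the data are small in a weighted Sobolev norm, the spinor approaches a free wave with a corrected phase, and it decays like $t^{-3/2}$ along timelike rays. The phase correction cannot be omitted \cite{cl2}.

Outside this regime there are solitary waves, found by Esteban-Georgiev-S\'er\'e \cite{egs}. Comech-Stuart \cite{cs} constructed small ones from the Choquard equation, using the fact that the Coulomb force acts as an attraction on waves of negative energy. The natural extension of the small data theory is therefore soliton resolution: a global solution should split into solitary waves and radiation. Such asymptotics are proposed for \eqref{md} by Komech \cite[Appendix A]{kom}. In view of the results above, the radiation has to be allowed a phase correction. To our knowledge this statement has been neither proved nor disproved.

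For Schr\"odinger equations, general decomposition theorems leave a weakly localized remainder, which might spread more slowly than a free wave; see Tao \cite{tao} and Liu-Soffer \cite{ls}. Examples for focusing nonlinear Schr\"odinger equations appear in the recent preprint \cite{wls}. A counterexample of another kind, for the quintic wave equation, is given in \cite{chs}. The rate $t^{2/3}$ is known as the separation rate of parabolic multisolitons of the gravitational Hartree equation \cite{kmr,wu} and as an expansion rate of gaseous stars \cite{hj}. Semiclassical expansions and limits on bounded time intervals were studied for \eqref{md} in \cite{sm}, and for the Maxwell-Klein-Gordon system in \cite{sal}.

\subsection{Main Theorem}
We allow very general terms in a resolution. A \emph{bound part} is a finite sum
\[
\Psi_b(t,x)=\sum_l\phi_l(t,x-x_l(t)),
\]
where the paths $x_l$ are arbitrary and each family $\{\phi_l(t)\}_t$ is precompact in $L^2$. This covers solitary waves and breathers. A \emph{modified free wave} is a function
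\[
\Psi_f(t)=\sum_\pm e^{\mp it\bra D+i\Theta_\pm(t,D)}\psi_\pm,\qquad\psi_\pm\in L^2,
\]
where $\Theta_\pm(t,\xi)$ is real and $C^1$ in $\xi\ne0$, and $t^{-1}\nabla_\xi\Theta_\pm\to0$ locally uniformly in $\xi\ne0$.

\begin{thm}\label{mainthm}
Let $0<Q_0<Q$ and $R=(9Q_0/8\pi)^{1/3}$. There exist $T>0$ and a smooth solution $(\psi,A)$ of \eqref{md} on $[T,\infty)\times\R^3$, in the Lorenz gauge, with the following properties for every $\ve>0$.
\begin{itemize}
\item[(i)] The charge equals $Q$. For each fixed $t$, the spinor $\psi(t)$ is a Schwartz function and $|\p_x^IF(t,x)|\les\bra x^{-2-|I|+\ve}$ for all multi-indices $I$. For every integer $k\ge0$,
\[
\limsup_{t\to\infty}\|\psi(t)\|_{H^k}^2\le2^kQ,\qquad\lim_{t\to\infty}\|F(t)\|_{H^k}=0.
\]
\item[(ii)] We have
\[
\lim_{t\to\infty}t\|\psi(t)\|_{L^\infty}=\sqrt{\tfrac23},\qquad
\sup_{|x|\le Rt^{2/3}}\Big|t^2|\psi(t,x)|^2-\tfrac23\Big|\les t^{-\frac13+\ve}.
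\]
In particular, the charge in $\{|x|\le Rt^{2/3}\}$ tends to $Q_0$. The velocity distribution $t^3|\psi(t,tv)|^2dv$ converges weakly to the sum of $Q_0\delta_0$ and an absolutely continuous measure.
\item[(iii)] For every bound part $\Psi_b$, every $\psi_\infty\in L^2$ and every bounded matrix-valued symbol $\mathsf m(t,\xi)$,
\begin{equation}\label{fail1}
\liminf_{t\to\infty}\|\psi(t)-\Psi_b(t)-\mathsf m(t,D)\psi_\infty\|_{L^2}^2\ge Q_0.
\end{equation}
For every bound part $\Psi_b$, every modified free wave $\Psi_f$ and every real function $\vartheta(t,x)$,
\begin{equation}\label{fail2}
\liminf_{t\to\infty}\|e^{i\vartheta(t)}\psi(t)-\Psi_b(t)-\Psi_f(t)\|_{L^2}^2\ge Q_0.
\end{equation}
\end{itemize}
\end{thm}

Thus \eqref{md} has a third type of asymptotic state besides solitary waves and radiation. It occurs at every value of the charge, and it can carry any fraction of the charge less than one.

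\begin{rem}
$(1)$ By \eqref{fail1} no Fourier multiplier restores the resolution, and by \eqref{fail2} the failure does not depend on the gauge.

$(2)$ Take $Q$ small and start the solution at a late time. By (i), we obtain data with Schwartz spinor and with $\|\psi\|_{H^k}+\|F\|_{H^k}$ arbitrarily small for which modified scattering fails. So the weighted smallness in \cite{fst,his,cl} cannot be replaced by smallness of these norms. The spatial decay of $F$ in (i) is, up to $\ve$, the best that the Gauss law permits.

$(3)$ The solutions are constructed from infinity, and we expect them to be unstable. We make no claim about generic data or about times before $T$.
\end{rem}

\subsection{Main idea}
A slowly varying wave of negative energy behaves like self-gravitating dust. Such dust has the Einstein-de Sitter solution, a homogeneous ball of density $\frac23t^{-2}$ and radius $Rt^{2/3}$. Its velocity and its effective Planck constant are both of size $t^{-1/3}$, which suggests an expansion in powers of $t^{-1/3}$. There are three obstacles.

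First, the ball has a sharp edge. We surround it by shells whose excess energy vanishes to infinite order at the edge. This is a Newtonian Lema\^itre-Tolman flow \cite{tol}. It is smooth, and its edge steepens only at a logarithmic rate.

Second, the corrections solve the linearized dust equations, which we can integrate from infinity only for sources of fast decay. For radial sources the equations reduce to an ODE on each shell, and slow decay is acceptable. A single spinor is never spherically symmetric, because its spin generates a magnetic field. However, the corresponding potential is azimuthal, and its leading effect on the density cancels. The non-radial source is then just small enough: the required inequality is $\frac79<\frac{10}9$.

Third, the approximate solution must be turned into an exact one. We integrate backward from large times, as in \cite{mer,kmr}. The spinor decays only like $t^{-1}$, and a direct energy estimate loses a factor $\exp(ct^{1/3})$ or more, which no power expansion can compensate. We prove an estimate with polynomial loss. For the Maxwell field we use the velocity of the dust as a multiplier, in the spirit of the modulated energy method \cite{bre,sal}. Then only the current relative to the dust appears. This current is gauge invariant, so we can split the potential at the length $\sqrt t$ and choose a gauge for each part. The fine part is placed in a gauge which gains a derivative. The coarse part is placed in the gauge where it vanishes along the flow, so that it acts only off the diagonal and is removed by a normal form. The latter is a linearization of Dirac's gauge \cite{dir}, and its role is similar to that of the phase in Grenier's WKB method \cite{gre}.

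\subsection{Organization of paper}
Section \ref{sec:pre} introduces the diagonalized equation, the dust flow and the symbol classes. Section \ref{sec:lin} treats potentials and the linearized dust equations. Section \ref{sec:non} contains the inductive step of the expansion. In Section \ref{sec:main} we state the two main propositions and construct the solution from them. They are proved in Sections \ref{sec:energy} and \ref{sec:app}. Section \ref{sec:asy} derives the asymptotic behavior.

\subsection{Notations}
\begin{enumerate}
\item We write $\nabla=\nabla_x$, $D=-i\nabla$ and $\bra\xi=(1+|\xi|^2)^{1/2}$, and we set $\|g\|_{H^k}=\|\bra D^kg\|_{L^2}$. The symbol $\p$ stands for derivatives in $(t,x)$.
\item Implicit constants may depend on $Q_0$, $Q$ and the number of derivatives. A bound containing $\ve$ holds for every $\ve>0$, with a constant depending on $\ve$. We write $O(t^{-\infty})$ for a quantity which is $O(t^{-N})$ for all $N$.
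\item We write $c=O_*(t^\tau)$ if $|\p^Ic|\les t^{\tau-|I|/2}$ for all $I$, uniformly in $x$. No $\ve$ is allowed here.
\item The function $\chi\in C^\infty(\R)$ equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. The time $T$ is large, and is increased finitely many times.
\end{enumerate}

\section{Preliminaries}\label{sec:pre}

\subsection{Set up for the Maxwell-Dirac system}
Let $\Pi_\pm=\frac12(1\pm\beta)$. For $p\in\R^3$ put
\[
\gamma(p)=\bra p,\qquad v(p)=\frac p{\gamma},\qquad
\cU(p)=\frac{1+\gamma-(\al\cdot p)\beta}{\sqrt{2\gamma(1+\gamma)}},\qquad\wt\al^k=\cU^*\al^k\cU.
\]
The Foldy-Wouthuysen matrix $\cU$ \cite{fw} is unitary and satisfies $\cU^*(\beta-\al\cdot p)\cU=\gamma\beta$. The anticommutator of $\beta-\al\cdot p$ and $\al^k$ is $-2p_k$. Hence
\begin{equation}\label{offdiag}
\Pi_-(\wt\al-v)\Pi_-=0.
\end{equation}
For a vector field $p(t,x)$ we define
\[
\cT_pu=\cU^*\al^\mu\p_\mu(\cU u)=\p_tu+\wt\al\cdot\nabla u+\Gamma u,\qquad j(p,u)=\bra{u,\wt\al u}.
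\]
The matrix $\Gamma=\cU^*\al^\mu\p_\mu\cU$ is linear in $\p p$, with coefficients smooth in $p$. We have
\begin{equation}\label{cont}
2\re\bra{u,\cT_pu}=\p_t|u|^2+\dv j(p,u).
\end{equation}
Given a potential $A$ and a real phase $S$, define $p$, $\omega$ and $u$ by
\begin{equation}\label{frame}
A+dS=(\omega-\gamma(p),\,p),\qquad\psi=e^{-iS}\cU(p)u.
\end{equation}
Then $\psi$ has density $|u|^2$ and current $j(p,u)$, and the Dirac equation becomes
\begin{equation}\label{defL}
\cL u:=\cT_pu+2i\gamma\Pi_+u-i\omega u=0.
\end{equation}

Fix a unit vector $\Xi$ in the range of $\Pi_-$. We call a vector field \emph{radial} if it has the form $\vp(t,|x|)x$. We call a spinor \emph{radial} if it has the form
\[
\big(\vp_1(t,|x|)+\vp_2(t,|x|)\,\al\cdot x\big)\Xi.
\]
If $p$ is radial, then $\beta$, $\cU$, $\cU^*$ and $\al^\mu\p_\mu$ preserve radial spinors, and also those with real $\vp_1,\vp_2$. A radial spinor has a radial density. Since $\bra{\Xi,\al^k\al^l\Xi}-\delta^{kl}$ is imaginary and antisymmetric, there is a fixed $\mathbf s\in\R^3$ such that, for radial $p$ and $u$,
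\begin{equation}\label{spin}
j(p,u)=j^{\rm rad}(p,u)+\vp(t,|x|)\,\mathbf s\times x.
\end{equation}
Here $j^{\rm rad}$ is the radial field obtained by averaging $O^{-1}j(t,Ox)$ over $O\in SO(3)$.

\subsection{The dust flow}
Define $\kappa>0$ by $\frac{4\pi}3\kappa^2=Q_0$. Choose a radial function $u_0\in C_c^\infty(\R^3)$ with $0\le u_0\le\kappa$ and $\int u_0^2=Q$, which equals $\kappa$ in a neighborhood of $\{|y|\le1\}$. Let its support lie in $\{|y|\le s_0\}$. With $s=|y|$, set
\[
M(s)=\frac1{4\pi}\int_{|y'|\le s}u_0^2\,dy',\qquad
\eta(s)=\begin{cases}0,&s\le1,\\ \eta_0e^{-1/(s-1)},&s>1,\end{cases}\qquad
c_\infty=\sqrt{2\eta}\,M^{1/3}.
\]
We take $\eta_0>0$ so small that $c_\infty\le\frac1{10}$.

For $z\ge0$ define $\Phi(z)$ by
\[
\int_0^{\Phi(z)}(2z+2/\ell)^{-1/2}d\ell=1.
\]
Then $\Phi$ is smooth on $[0,\infty)$, $\Phi'>0$, $\Phi(0)^3=\frac92$, and $\Phi/\sqrt{2z}\to1$ as $z\to\infty$. Put
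\[
z=t^{2/3}\eta(s),\qquad r(t,s)=(Mt^2)^{1/3}\Phi(z),\qquad\lam=\frac rs,\qquad X(t,y)=\lam y.
\]
A dot denotes $\p_t$ at fixed $y$. By scaling, $\int_0^r(c_\infty^2+2M/\ell)^{-1/2}d\ell=t$. Therefore
\begin{equation}\label{kepler}
\dot r^2=c_\infty^2+\frac{2M}r,\qquad\ddot r=-\frac M{r^2},\qquad\lim_{t\to\infty}\frac rt=c_\infty(s).
\end{equation}
The first identity says that $\frac23(\Phi+z\Phi')=(2z+2/\Phi)^{1/2}$. From this equation and its derivatives we get
\begin{equation}\label{Phi}
\Phi\sim(1+z)^{1/2},\qquad\Phi'\sim(1+z)^{-1/2},\qquad|\Phi^{(k)}|\les(1+z)^{1/2-k}.
\end{equation}

We work in the region
\[
\Omega=\{(t,X(t,y)):t\ge T,\ |y|\le s_0+2\}
\]
and use both $(t,x)$ and $(t,y)$ as coordinates there. The subset $\{|y|\le s_0\}$ is called the \emph{tube}. With $\cK=(-\Delta)^{-1}$, let
\[
\cJ=\det\nabla_yX,\qquad\bar\rho=\frac{u_0^2}{\cJ},\qquad\bar v=\dot X,\qquad\bar E=-\nabla\cK\bar\rho=\frac{Mx}{r^3}.
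\]
Then $\ddot X=-\bar E$. In the core the flow is explicit:
\begin{equation}\label{core}
X=Rt^{2/3}y,\qquad\bar\rho=\frac2{3t^2}\qquad(|y|\le1).
\end{equation}
Let $Z$ denote any of the fields $t\p_t,\p_{y_1},\p_{y_2},\p_{y_3}$ in the coordinates $(t,y)$.

\begin{lemma}\label{lem:dust}
For $T$ large, the following hold in $\Omega$. We have $|X|\le t/8$ and $|\bar v|\le1/8$, and the functions $\lam/t$ and $\dot\lam$ decrease in $t$. Moreover,
\begin{gather}
\lam\sim t\dot\lam\sim t^{2/3}+|X|,\qquad\p_sr\gtrsim\lam,\qquad|Z^I\lam|\les t^\ve\lam,\label{dust1}\\
\frac{\kappa^2}{\cJ}\le\frac2{3t^2},\qquad\frac M{r^3}\le\frac2{9t^2},\qquad|\nabla\bar v|\les\frac1t.\label{dust2}
\end{gather}
\end{lemma}

\begin{proof}
The first assertions follow from \eqref{kepler}, since $r$ is concave in $t$ and vanishes at $t=0$. The function $M^{1/3}/s$ is smooth and positive, so \eqref{Phi} gives the first part of \eqref{dust1}.

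We have $|\eta^{(k)}|\les\eta\,(1+|\log\eta|)^{2k}$. Treating $\eta\ge1/t$ and $\eta\le1/t$ separately, we find $|Z^Iz|\les t^\ve(1+z)$. With \eqref{Phi}, this bounds $Z^I\lam$. Next,
\begin{equation}\label{rs}
\frac{\p_sr}r=\frac{M'}{3M}+\frac{z\Phi'(z)}{(s-1)^2\Phi(z)},
\end{equation}
where the last term is zero for $s\le1$. Both terms are nonnegative. The first is $\gtrsim1/s$ where $u_0=\kappa$. Elsewhere $z\gtrsim t^{2/3}$, and the second is $\gtrsim1$. Thus $\p_sr\gtrsim\lam$.

By \eqref{rs}, $\cJ=r^2\p_sr/s^2\ge\frac13t^2\Phi^3u_0^2\ge\frac32t^2u_0^2$. Where $u_0\ne\kappa$, we have $\cJ\gtrsim\lam^3\gtrsim t^3$. This proves the first bound in \eqref{dust2}. The second follows from $M/r^3=t^{-2}\Phi^{-3}$. Finally, $\nabla\bar v$ is symmetric with eigenvalues $\dot r/r$ and $\p_s\dot r/\p_sr$. Differentiating $t\dot r=\frac23(Mt^2)^{1/3}(\Phi+z\Phi')$ in $s$ and comparing with \eqref{rs}, we get $|t\p_s\dot r|\les\p_sr$.
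\end{proof}

\subsection{Vector fields and symbol classes}
Let $\cS^{\tau,m}$ be the class of smooth functions on $\Omega$ such that $|Z^Ig|\les t^{\tau+\ve}\lam^m$ for all $I$. By \eqref{dust1}, the quantities $\lam^{-1}\nabla_yX$, $\lam(\nabla_yX)^{-1}$, $t\bar v/\lam$ and $Z\lam/\lam$ belong to $\cS^{0,0}$. So an equivalent condition in the coordinates $(t,x)$ is
\begin{equation}\label{euler}
|\p_t^l\p_x^Ig|\les t^{\tau-l+\ve}(t^{2/3}+|x|)^{m-|I|}\qquad\text{for all }l,I.
\end{equation}
We write $\cS^\tau=\cS^{\tau,0}$. A subscript $c$ means that the support lies in the tube. For spinors we use $\cP^\tau=\cS_c^{\tau,-3/2}$. Exponents add under multiplication. Since $t^{2/3}\les\lam\les t$,
\[
\cS^{\tau,m}\subset\cS^{\tau-\frac23,m+1}\cap\cS^{\tau+1,m-1},\qquad\p\,\cS^{\tau,m}\subset\cS^{\tau,m-1}.
\]
These rules will be used without comment. Define $\bar p$ by $v(\bar p)=\bar v$, and let $\bar u=u_0\cJ^{-1/2}\Xi$. Then
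\[
\bar v,\bar p\in\cS^{-1,1},\qquad\bar E\in\cS^{0,-2},\qquad\cJ^m\in\cS^{0,3m},\qquad\bar u\in\cP^0.
\]

We need three transport operators:
\[
\cM=\p_t+\bar v\cdot\nabla,\qquad\cC n=\p_tn+\dv(\bar vn)=\cJ^{-1}\cM(\cJ n),\qquad\cT_0=\cJ^{-1/2}\cM\cJ^{1/2}.
\]
We invert them by means of $\cM^{-1}g=-\int_t^\infty g(t',y)\,dt'$. This operator preserves support in the tube. Since $\lam/t$ decreases,
\begin{equation}\label{transport}
\cM^{-1}:\cS^{\tau-1,m}\to\cS^{\tau,m}\qquad\text{if }m\ge0\text{ and }\tau+m<0.
\end{equation}

\begin{lemma}\label{lem:T0}
We have $\Pi_-\cT_{\bar p}\Pi_-=\cT_0\Pi_-$.
\end{lemma}

\begin{proof}
By \eqref{offdiag} the two sides differ by a multiplication operator. We test it on $\cJ^{-1/2}\Xi$, which $\cT_0$ annihilates. This spinor is radial with real coefficients, so $\Pi_-\cT_{\bar p}(\cJ^{-1/2}\Xi)=\vp\,\Xi$ with $\vp$ real. By \eqref{cont}, $2\cJ^{-1/2}\vp=\cC\cJ^{-1}=0$. The same argument applies to every unit vector in the range of $\Pi_-$.
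\end{proof}

\section{Linear estimates}\label{sec:lin}

\subsection{Potential estimates}
For $0\le\nu\le1$ and $h$ supported in the tube, let
\[
\cW_\nu h(t,x)=\frac1{4\pi}\int\frac{h(t+\nu|x-x'|,x')}{|x-x'|}\,dx'.
\]
Then $\cW_0=\cK$, and $\cW:=\cW_1$ is the advanced inverse of $\p_t^2-\Delta$. These operators commute with $\p$ and with rotations.

\begin{lemma}\label{lem:pot}
The operators $\cK$ and $\cW$ map $\cS_c^{\tau,-2}$ into $\cS^\tau$, and hence $\cS_c^{\tau,-3}$ into $\cS^{\tau-2/3}$. If $h\in\cS_c^{\tau,-3}$, then $(\cW-\cK)h\in\cS^{\tau-1}$, and on $[T,\infty)\times\R^3$ we have
\begin{equation}\label{potglobal}
|\p^I\cW h|\les(t+|x|)^{\tau+\ve}(t^{2/3}+|x|)^{-1-|I|}.
\end{equation}
\end{lemma}

\begin{proof}
Put $t'=t+\nu|x-x'|$ and $L=t^{2/3}+|x|$. On the support of the integrand $|x'|\le t'/8$, so $t'\sim t+\nu|x|$. We also have
\[
(\cW-\cK)h=\frac1{4\pi}\int_0^1\!\!\int(\p_th)(t',x')\,dx'd\nu.
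\]
In all these integrals a time derivative gains $1/t'$ by \eqref{euler}. We claim that a space derivative gains $1/L$.

If $|x|\le t^{2/3}$, take $x-x'$ as the variable of integration and differentiate $h$. Near a point $x_0$ with $|x_0|\ge t^{2/3}$, split $h$ with the cutoff $\chi(4|x'|/|x_0|)$. The part where $|x'|\ge|x_0|/4$ is treated as before. In the part where $|x'|\le|x_0|/2$, differentiate the kernel and $t'$. Each derivative then gains $|x_0|^{-1}+\nu/t'\les1/L$. This proves the claim.

It remains to bound
\[
\int_{|x'|\les t+|x|}(t^{2/3}+|x'|)^{-m}|x-x'|^{-l}dx'.
\]
This is $\les\log(t+|x|)$ for $(m,l)=(2,1)$ and $(3,0)$, and $\les L^{-1}\log(t+|x|)$ for $(m,l)=(3,1)$.
\end{proof}

\subsection{Estimates for the linearized dust}

\begin{lemma}\label{lem:solve}
Let $g\in\cS^{-2/3-\sigma}$ be real. Assume either that $\sigma\ge\frac43$, or that $\frac13\le\sigma\le1$ and $g$ is radial. Then the system
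\begin{equation}\label{lindust}
\cM\theta=\cK n+g,\qquad\cC n+\dv(\bar\rho\nabla\theta)=0
\end{equation}
has a smooth real solution on $\Omega$ with
\[
n\in\cS_c^{-\sigma,-3},\qquad\nabla\theta\in\cS^{-1-\sigma,1}\cap\cS^{0,-1}.
\]
In the first case $\theta\in\cS^{1/3-\sigma}$. In the second case $\theta$ and $n$ are radial.
\end{lemma}

\begin{proof}
Let $\PP=\nabla\Delta^{-1}\dv$ be the orthogonal projection onto gradients. We look for a displacement field $\zeta$ satisfying
\begin{equation}\label{disp}
\ddot\zeta=\cH\zeta+\nabla g,\qquad\cH\zeta:=\PP(\bar\rho\zeta)-(\nabla\bar E)\zeta.
\end{equation}
Given $\zeta$, put $n=-\dv(\bar\rho\zeta)$ and $\varpi=\dot\zeta-(\nabla\bar v)\zeta$. Then $\cJ n=-\dv_y(u_0^2(\nabla_yX)^{-1}\zeta)$, and the time derivative of $(\nabla_yX)^{-1}\zeta$ is $(\nabla_yX)^{-1}\varpi$. Moreover, $\nabla\cK n=\PP(\bar\rho\zeta)$, the matrix $\nabla\bar v$ is symmetric, and $\cM\nabla\bar v=-\nabla\bar E-(\nabla\bar v)^2$. These identities give
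\begin{equation}\label{disp2}
\cC n+\dv(\bar\rho\varpi)=0,\qquad\cM\big((\nabla_yX)^T\varpi\big)=\nabla_y(\cK n+g).
\end{equation}

\textbf{Case 1: $\frac13\le\sigma\le1$ and $g$ is radial.}
The radial eigenvalue of $\nabla\bar E$ is $\bar\rho-2M/r^3$, and the tangential one is $M/r^3$. Radial fields are gradients, so $\cH\zeta=2Mr^{-3}\zeta$ for radial $\zeta$. By \eqref{kepler}, $\bar v=\dot\lam y$ solves the homogeneous equation. For $\zeta=c\,\bar v$, equation \eqref{disp} becomes
\[
\cM(\dot\lam^2\dot c)=\frac{\dot\lam}{\p_sr}\,\frac{\p_sg}s.
\]
Since $s^{-1}\p_sg=\int_0^1(\Delta_yg)(t,\ell y)\ell^2d\ell$, the right side lies in $\cS^{-5/3-\sigma}$. Let $h\in\cS^{-2/3-\sigma}$ be its image under $\cM^{-1}$, and set
\[
c(t,y)=\int_T^t(\dot\lam^{-2}h)(t',y)\,dt'.
\]
We have $\dot\lam^{-2}\in\cS^{2,-2}\subset\cS^{2/3}$ and $\sigma\le1$, so $c\in\cS^{1-\sigma}$. Since $\dot\lam^{-2}$ increases in $t$ and $h\in\cS^{-1}$, we also have $c\in\cS^{2,-2}$. Hence $\zeta\in\cS^{-\sigma,1}\cap\cS^{1,-1}$, which gives
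\[
n\in\cS_c^{-\sigma,-3},\qquad\varpi\in\cS^{-1-\sigma,1}\cap\cS^{0,-1}.
\]
The radial field $\varpi$ is the gradient of a radial function $\theta$. By \eqref{disp2}, $\cM\theta-\cK n-g$ depends only on $t$. Adding a function of $t$ to $\theta$, we obtain \eqref{lindust}.

\textbf{Case 2: $\sigma\ge\frac43$.}
We solve \eqref{disp} on $\BB=\{|y|<s_0+1\}$. Write
\[
\cH=\big(\PP-\tfrac12\big)\bar\rho+\big(\tfrac12\bar\rho-\nabla\bar E\big).
\]
The operator $\PP-\frac12$ has norm $\frac12$ on $L^2(dx)$, and $dx=\cJ dy$. So the first term has norm at most $\frac12\sup\kappa^2/\cJ\le\frac13t^{-2}$ on $L^2(\BB,dy)$. The second term is a symmetric matrix with eigenvalues $\frac12\bar\rho-M/r^3$ and $2M/r^3-\frac12\bar\rho$. By \eqref{dust2} these have modulus at most $\frac49t^{-2}$. Thus
\begin{equation}\label{79}
\|\cH(t)\|_{L^2(\BB)\to L^2(\BB)}\le\tfrac79\,t^{-2}.
\end{equation}

We next estimate commutators. Let $Y$ be a spatial vector field, acting componentwise, with Jacobian matrix $\nabla Y$. If $G$ is a gradient, so is $YG+(\nabla Y)^TG$. If $G$ is divergence free, so is $YG-(\nabla Y)G+(\dv Y)G$. It follows that
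\begin{equation}\label{commP}
[Y,\PP]=-(1-\PP)(\nabla Y)^T\PP-\PP(\nabla Y-\dv Y)(1-\PP).
\end{equation}
Write the fields $Z$ in the coordinates $(t,x)$, and multiply their spatial parts by $\chi(|y|-s_0)$. The resulting fields are defined on all of $\R^3$ and agree with $Z$ on $\BB$. The Jacobians of their spatial parts lie in $\cS^0$, and $t\p_t$ commutes with $\PP$. By iterating \eqref{commP}, all their repeated commutators with $\PP$ have norm $\les t^\ve$ on $L^2(dx)$. Also $|Z^I\bar\rho|+|Z^I\nabla\bar E|\les t^\ve\cJ^{-1}$. Converting to $L^2(dy)$ as above, we get
\begin{equation}\label{commH}
\|[\p_y^I,\cH]\|_{H^{|I|-1}(\BB)\to L^2(\BB)}+\|(t\p_t)^l\cH\|_{H^k(\BB)\to H^k(\BB)}\les t^{-2+\ve}.
\end{equation}

Fix $k$ and a small $\delta>0$, and let $|\zeta|_t=\sum_{|I|\le k}t^{-\delta|I|}\|\p_y^I\zeta\|_{L^2(\BB)}$. By \eqref{79} and \eqref{commH}, $|\cH(t)\zeta|_t\le t^{-2}|\zeta|_t$ for large $t$. Consider the equation
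\[
\zeta(t)=\int_t^\infty(t'-t)(\cH\zeta+\nabla g)(t')\,dt'
\]
in the norm $\sup_tt^\nu|\zeta(t)|_t$, where $\nu=\sigma-\frac23-\delta$. The inhomogeneous term has finite norm, because $\nabla g\in\cS^{-4/3-\sigma}$. With $\nu'=\nu-k\delta$,
\[
\int_t^\infty(t'-t)(t'/t)^{k\delta}\,t'^{-2-\nu}dt'=\frac{t^{-\nu}}{\nu'(\nu'+1)}.
\]
As $\delta\to0$, $\nu'(\nu'+1)$ tends to a limit which is at least $\frac23\cdot\frac53=\frac{10}9$. So for small $\delta$ the equation is solved by contraction for large $t$. The solution extends to $t\ge T$, since \eqref{disp} is a linear ODE in $H^k(\BB)$. By uniqueness for $k=0$, it does not depend on $k$ or $\delta$.

Hence $\zeta$ and $t\dot\zeta$ are $O(t^{2/3-\sigma+\ve})$ in every $H^k(\BB)$. Higher time derivatives are bounded by \eqref{disp} and \eqref{commH}. So $\zeta$ obeys the bounds of $\cS^{2/3-\sigma}$ on $\BB$, and $n\in\cS_c^{-\sigma,-3}$.

Define $\theta=\cM^{-1}(\cK n+g)\in\cS^{1/3-\sigma}$ on $\Omega$. Its gradient lies in $\cS^{1/3-\sigma,-1}\subset\cS^{-1-\sigma,1}\cap\cS^{0,-1}$. By \eqref{disp2}, $(\nabla_yX)^T\varpi-\nabla_y\theta$ is independent of $t$ on $\BB$, and it tends to zero. Therefore $\varpi=\nabla\theta$ on $\BB$, and \eqref{lindust} follows.
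\end{proof}

\section{Nonlinear estimates}\label{sec:non}

\subsection{Estimates for the errors}
A \emph{state} is a triple $(S,p,u)$ of smooth functions on $\Omega$, with $S$ and $p$ real, such that
\[
p-\bar p\in\cS^{0,-1},\qquad u-\bar u\in\cP^{-1/3},\qquad\Pi_+u\in\cP^{-2/3}.
\]
Note that $p$ is bounded and belongs to $\cS^{-1,1}$. Guided by \eqref{frame} and \eqref{defL} with $A=(-\cW|u|^2,\cW j)$, we define the errors
\begin{align*}
\cE_1&=\p_tS+\gamma(p)-\cW|u|^2,&\cE_2&=p-\nabla S-\cW j(p,u),\\
\cE_3&=\Pi_-\cT_pu,&\cE_4&=\Pi_+\cT_pu+2i\gamma(p)\Pi_+u.
\end{align*}
The state has \emph{order} $\sigma$ if
\begin{equation}\label{order}
\cE_1,\cE_2\in\cS^{-2/3-\sigma},\qquad\cE_3\in\cP^{-1-\sigma},\qquad\cE_4\in\cP^{-1/3-\sigma}.
\end{equation}
It has \emph{radial order} $\sigma$ if $S,p,u$ are radial and \eqref{order} holds with $j^{\rm rad}$ in place of $j$ in $\cE_2$.

Let $p$ and $p+q$ belong to states, with $q\in\cS^{\tau',1}$. The form of $\cT_p$ gives
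\begin{equation}\label{diffT}
\cT_p:\cP^\tau\to\cP^{\tau-2/3},\qquad\cT_{p+q}-\cT_p:\cP^\tau\to\cP^{\tau+\tau'}.
\end{equation}
In particular, $\cT_p-\cT_{\bar p}$ maps $\cP^\tau$ into $\cP^{\tau-4/3}$.

\begin{lemma}\label{lem:incr}
Let $\sigma\ge\frac13$. Let $(S,p,u)$ and $(S',p',u')=(S',p+q,u+h)$ be states with
\[
q\in\cS^{-1-\sigma,1},\qquad h\in\cP^{-\sigma},\qquad\Pi_+h\in\cP^{-1/3-\sigma}.
\]
Mark the quantities of the second state by primes. Then
\begin{equation}\label{incr1}
\cW(j'-j)\in\cS^{-1-\sigma},\qquad\cE_4'-\cE_4-2i\gamma(p)\Pi_+h\in\cP^{-2/3-\sigma},
\end{equation}
and the first relation also holds for $j^{\rm rad}$. Suppose in addition that $\Pi_+h=0$ and
\begin{equation}\label{heq}
\cT_0h=-\cE_3-\Pi_-(\cT_{p'}-\cT_p)\bar u.
\end{equation}
Then $\cE_3'\in\cP^{-4/3-\sigma}$, and $n_1=2\re\bra{\bar u,h}$ satisfies
\begin{gather}
\cC n_1=-2\re\bra{\bar u,\cE_3}-\dv\big(\bar\rho\,(v(p')-v(p))\big),\label{n1}\\
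\cW(|u'|^2-|u|^2)-\cK n_1\in\cS^{-1-\sigma}.\label{incr2}
\end{gather}
\end{lemma}

\begin{proof}
Write $j=v(p)|u|^2+\bra{u,(\wt\al-v)u}$. Here $v(p)\in\cS^{-1,1}$, and by \eqref{offdiag} each term in the last expression contains a factor $\Pi_+u$. In $j'-j$, the terms containing $q$ or $vh$ lie in $\cS_c^{-1-\sigma,-2}$. The others contain $\Pi_+h$, or both $h$ and $\Pi_+u$. They lie in $\cS_c^{-1/3-\sigma,-3}\subset\cS_c^{-1-\sigma,-2}$. Averaging over rotations preserves this class, so Lemma \ref{lem:pot} gives the claims about the currents. The second expression in \eqref{incr1} equals
\[
\Pi_+(\cT_{p'}-\cT_p)u+\Pi_+\cT_{p'}h+2i(\gamma(p')-\gamma(p))\Pi_+u'.
\]
It lies in $\cP^{-2/3-\sigma}$ by \eqref{diffT} and $q\in\cS^{-\sigma}$.

Under the additional assumptions, Lemma \ref{lem:T0} and \eqref{diffT} give
\[
\cE_3'=\Pi_-(\cT_{p'}-\cT_p)(u-\bar u)+\Pi_-(\cT_{p'}-\cT_{\bar p})h\in\cP^{-4/3-\sigma}.
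\]
Since $\cT_0\bar u=0$, we have $\cC n_1=2\re\bra{\bar u,\cT_0h}$. Then \eqref{n1} follows from \eqref{cont} and $j(p,\bar u)=\bar\rho\,v(p)$. Finally, $n_1\in\cS_c^{-\sigma,-3}$ and
\[
|u'|^2-|u|^2-n_1=2\re\bra{u-\bar u,h}+|h|^2\in\cS_c^{-1/3-\sigma,-3}.
\]
So \eqref{incr2} follows from Lemma \ref{lem:pot}.
\end{proof}

If $\cE_3\in\cP^{-1-\sigma}$ and $q\in\cS^{-1-\sigma,1}$, then by \eqref{transport} equation \eqref{heq} has a solution $h\in\cP^{-\sigma}$ with $\Pi_+h=0$. We always use this solution.

\begin{lemma}\label{lem:step}
\begin{itemize}
\item[(i)] From a state of order $\sigma\ge\frac43$ one obtains a state of order $\sigma+\frac13$ by adding an element of $\cS^{1/3-\sigma}\times\cS^{-\sigma}\times\cP^{-\sigma}$.
\item[(ii)] If there is a state of radial order $\sigma\in[\frac13,1]$, then there is one of radial order $\sigma+\frac13$.
\end{itemize}
\end{lemma}

\begin{proof}
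We prove both parts together. In case (ii) all the corrections below are radial.

\emph{Correction of $\cE_2$ and $\cE_4$.} Add $q=-\cE_2$ to $p$, and add $h=-\cE_4/(2i\gamma(p))$ to $u$. The result is a state, since $q\in\cS^{-1}\subset\cS^{0,-1}$ and $h\in\cP^{-2/3}$. By \eqref{incr1}, its errors $\cE_2$ and $\cE_4$ satisfy \eqref{order} with $\sigma+\frac13$. By Lemma \ref{lem:pot} and \eqref{diffT}, its errors $\cE_1$ and $\cE_3$ still satisfy \eqref{order} with $\sigma$. We rename this state $(S,p,u)$.

\emph{Correction of $\cE_1$ and $\cE_3$.} Let $n_0\in\cS_c^{-\sigma,-3}$ solve $\cC n_0=-2\re\bra{\bar u,\cE_3}$. Apply Lemma \ref{lem:solve} to
\[
g=\cK n_0-\cE_1\in\cS^{-2/3-\sigma}
\]
to get $\theta$ and $n$. Put $S'=S+\theta$ and $q=\nabla\theta$, and let $h$ solve \eqref{heq}. This defines a state. By Lemma \ref{lem:incr}, the errors $\cE_2'$, $\cE_3'$ and $\cE_4'$ satisfy \eqref{order} with $\sigma+\frac13$.

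It remains to consider $\cE_1'$. The differential of $v$ at $0$ is the identity, and $p,p'\in\cS^{-1,1}$. So $v(p')-v(p)-q\in\cS^{-2-\sigma,2}$. By \eqref{n1} and \eqref{lindust}, $\cC(n_1-n_0-n)\in\cS_c^{-2-\sigma,-2}$. Since $\cJ(n_1-n_0-n)\to0$ as $t\to\infty$, we may use \eqref{transport} with $m=1$ to get
\[
n_1-n_0-n\in\cS_c^{-1-\sigma,-2}.
\]
Moreover,
\[
\gamma(p')-\gamma(p)-\bar v\cdot q=q\cdot\int_0^1\big(v(p+\ell q)-v(\bar p)\big)d\ell\in\cS^{-1-\sigma},
\]
because the integral lies in $\cS^{0,-1}$. By \eqref{incr2} and Lemma \ref{lem:pot}, we conclude that, modulo $\cS^{-1-\sigma}$,
\[
\cE_1'\equiv\cE_1+\cM\theta-\cK(n_0+n)=0.\qedhere
\]
\end{proof}

\subsection{Estimates for the spin current}
The next lemma connects the two ranges of $\sigma$ in Lemma \ref{lem:step}.

\begin{lemma}\label{lem:spin}
If there is a state of radial order $\frac43$, then there is a state of order $\frac43$.
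\end{lemma}

\begin{proof}
The field $v(p)|u|^2$ is radial, and $\bra{u,(\wt\al-v)u}\in\cS_c^{-2/3,-3}$. Hence
\[
q:=\cW(j-j^{\rm rad})\in\cS^{-4/3}\subset\cS^{-2,1}\cap\cS^{0,-1}.
\]
Keep $S$, add $q$ to $p$, and add the solution $h\in\cP^{-1}$ of \eqref{heq} to $u$. The choice of $q$ cancels the part of the current that was omitted from $\cE_2$. So Lemma \ref{lem:incr} with $\sigma=1$ gives $\cE_2'\in\cS^{-2}$ for the full current, as well as $\cE_3'\in\cP^{-7/3}$ and $\cE_4'\in\cP^{-5/3}$.

By \eqref{spin}, $q$ has the form $\vp(t,|x|)\,\mathbf s\times x$. Therefore
\[
p\cdot q=0,\qquad\dv\big(\bar\rho\,q/\gamma(p)\big)=0.
\]
By the first identity, $\gamma(p')-\gamma(p)$ and $v(p')-v(p)-q/\gamma(p)$ lie in $\cS^{-8/3}$. By the second identity and \eqref{n1}, we then have $\cC n_1\in\cS_c^{-7/3,-3}$. Thus $n_1\in\cS_c^{-4/3,-3}$ and $\cK n_1\in\cS^{-2}$. Now \eqref{incr2} shows that $\cE_1'\in\cS^{-2}$.
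\end{proof}

\section{Proof of main theorem}\label{sec:main}

The construction rests on two propositions.

\begin{prop}[Approximate solution]\label{prop:app}
There are smooth $S$, $A^\circ$ and $u$ on $[T,\infty)\times\R^3$ with the following properties. Here $p$, $\omega$ and $\cL$ are defined from $A^\circ$ and $S$ by \eqref{frame} and \eqref{defL}, and $E^\circ,B^\circ$ are the fields of $A^\circ$.
\begin{itemize}
\item[(i)] The spinor $u$ is supported in the tube and $u-\bar u\in\cP^{-1/3}$. On the tube, $p-\bar p$ obeys the bounds of $\cS^{0,-1}$. Moreover,
\begin{equation}\label{Aapp}
|\p^IA^\circ|\les(t+|x|)^\ve(t^{2/3}+|x|)^{-1-|I|}.
\end{equation}
\item[(ii)] The functions
\[
\cR_D=\cL u,\qquad\cR_M=\p_tE^\circ-\curl B^\circ+j(p,u),\qquad\dv E^\circ-|u|^2,\qquad\p^\mu A_\mu^\circ
\]
and all their derivatives are $O((t+|x|)^{-\infty})$.
\item[(iii)] We have $|p|\le1$, $|\omega|\les t^{-1/2}$, and
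\begin{equation}\label{coef}
\p p=O_*(t^{-1}),\quad\p\omega=O_*(t^{-3/2}),\quad u=O_*(t^{-1}),\quad\Pi_+u=O_*(t^{-3/2}).
\end{equation}
\end{itemize}
\end{prop}

In this section and the next, $\gamma$, $v$, $\wt\al$ and $j$ are evaluated at this $p$. For a one-form $a=(a_0,\ba)$ and a spinor $w$ we write
\[
\wt a=a_0+\ba\cdot\wt\al,\qquad\fj(w)=2\re\bra{u,(\wt\al-v)w}.
\]
Thus $\fj(w)$ is the linearized current relative to the flow. For $T_1\ge T$ and $N\ge1$ let
\[
[g]_k^2=\sum_{|I|\le k}\int_{T_1}^\infty\!\!\int_{\R^3}t^{2N+|I|}|\p^Ig|^2dxdt.
\]
We call $g$ \emph{admissible} if $g\in C^\infty([T_1,\infty);H^m)$ for all $m$, and $g$ vanishes for large $t$.

\begin{prop}[Energy estimates]\label{prop:energy}
Let $w$ and $a=(0,\ba)$ be admissible. Put $e=-\p_t\ba$, $b=\curl\ba$, $f=(e,b)$ and
\[
G_D=\cL w-i\wt au,\qquad G_M=\p_te-\curl b+v\dv e+\fj(w).
\]
For each $k$ there are $N_k$ and $C_k$ such that, for all $N\ge N_k$ and $T_1\ge T$,
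\[
[f]_k+[t^{-1}a]_k+[t^{-1}w]_k\le C_k\big([tG_D]_k+[tG_M]_k\big).
\]
\end{prop}

These are proved in Sections \ref{sec:app} and \ref{sec:energy}, respectively. Assuming them, we now construct the solution and prove part (i) of Theorem \ref{mainthm}. Parts (ii) and (iii) are proved in Section \ref{sec:asy}.

\emph{The bootstrap argument.} For a large integer $l$ let $\chi_l=\chi(t/l)$. We solve
\begin{equation}\label{pert}
\left\{\begin{aligned}
\cL w&=i\wt a(u+w)-\chi_l\cR_D,\\
\p_te-\curl b&=j(u)-j(u+w)-\chi_l\cR_M,\\
\p_tb+\curl e&=0,\qquad\p_t\ba=-e
\end{aligned}\right.
\end{equation}
backward in time, with $a=(0,\ba)$ and all unknowns zero for $t\ge2l$. This is a semilinear symmetric hyperbolic system whose coefficients are bounded with all derivatives. By the usual energy and Moser estimates (see \cite[Chapter 2]{maj}), it has a local solution in every $H^m$. The solution continues as long as it is bounded, and its $H^m$ norms on a finite interval are controlled by the data and that bound. Clearly $b=\curl\ba$.

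Let $g=\dv e-|u+w|^2+|u|^2$. By \eqref{cont} and \eqref{pert},
\[
\p_tg=\chi_l\big(2\re\bra{u,\cR_D}-\dv\cR_M\big)-2(1-\chi_l)\re\bra{w,\cR_D}.
\]
In the notation of Proposition \ref{prop:energy},
\[
G_D=i\wt aw-\chi_l\cR_D,\qquad G_M=vg-\bra{w,(\wt\al-v)w}-\chi_l\cR_M.
\]
Fix $k\ge3$ and $N\ge\max(N_k,k+4)$. For $T_1$ in the interval of existence, put
\[
\cX(T_1)=[f]_k+[t^{-1}a]_k+[t^{-1}w]_k.
\]
The constants in the next two displays depend on $k$ and $N$, but not on $l$ or $T_1$. The space $H^k$ is an algebra on time slabs of length one. Summing over such slabs, and using Hardy's inequality in $t$ for the second bound, we get
\[
[t\,g_1g_2]_k\les T_1^{-1}[t^{-1}g_1]_k[t^{-1}g_2]_k,\qquad[tg]_k\les[t^2\p_tg]_k.
\]
Since $\cR_D$ and $\cR_M$ decay rapidly, Proposition \ref{prop:energy} now gives
\[
\cX(T_1)\les T_1^{-1}(1+\cX(T_1))^2.
\]
The function $\cX$ is continuous and vanishes for $T_1\ge2l$. So there is $T_{k,N}$, independent of $l$, such that $\cX(T_1)\le1$ for $T_1\ge T_{k,N}$. By Sobolev embedding the solution stays bounded, and therefore it exists on $[T_{k,N},\infty)$.

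Replace $T$ by $T_{k,N}$ for one such pair $(k,N)$. For any other pair, the bounds on $[T_{k,N},\infty)$ extend to $[T,\infty)$ uniformly in $l$, by the uniform $L^\infty$ bound. A subsequence therefore converges in $C^\infty_{\rm loc}$ to a solution of \eqref{pert} with $\chi_l$ replaced by $1$. It satisfies
\begin{equation}\label{rapid}
\|\p^I(w,a,f)(t)\|_{L^2}=O(t^{-\infty})\qquad\text{for all }I.
\end{equation}

\emph{The Gauss law and the gauge.} The pair $(e^{-iS}\cU(u+w),A^\circ+a)$ solves the Dirac equation and the equation for $\p_tE$. Hence $\dv E-|u+w|^2$ is independent of $t$. It tends to zero by Proposition \ref{prop:app}(ii) and \eqref{rapid}, so it vanishes. Thus the pair solves \eqref{md}.

Next, $\p^\mu(A^\circ+a)_\mu$ obeys the bounds \eqref{rapid}. So does the solution $\vartheta_0$ of $\p^\mu\p_\mu\vartheta_0=-\p^\mu(A^\circ+a)_\mu$ given by Duhamel's formula from $t=\infty$. Then
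\begin{equation}\label{solution}
\psi=e^{i\vartheta_0-iS}\cU(u+w),\qquad A=A^\circ+a+d\vartheta_0
\end{equation}
is a solution in the Lorenz gauge.

\emph{Proof of Theorem \ref{mainthm}{\rm(i)}.} Since $u-\bar u\in\cP^{-1/3}$,
\begin{equation}\label{modulus}
\big\||\psi|-\sqrt{\bar\rho}\,\big\|_{L^2}+t\big\||\psi|-\sqrt{\bar\rho}\,\big\|_{L^\infty}\les t^{-1/3+\ve}.
\end{equation}
So the conserved charge is $\int\bar\rho=Q$. On the tube, $\nabla S=p-\bA^\circ$ has length at most one for large $t$, and its derivatives tend to zero uniformly. The derivatives of $\cU u$ tend to zero in $L^2$. This gives the bound for $\|\psi\|_{H^k}$. The decay of $\|F\|_{H^k}$ follows from \eqref{Aapp} and \eqref{rapid}.

For large $\ell$, consider the region $\{T\le t\le\ell,\ |x|\ge2\ell-t\}$, in which $u=0$. The charge in its time slices is nondecreasing in $t$, and at $t=\ell$ it is $O(\ell^{-\infty})$ by \eqref{rapid}. Hence $w$ is $O(\ell^{-\infty})$ in $L^2$ on each slice. The same is then true of the source $j(w)+\cR_M$ in the Maxwell equations for $f$. By the local energy inequality and \eqref{rapid}, it is also true of $f$. Interpolating with the $H^m$ bounds, we see that $\psi(t)$ and $f(t)$ are Schwartz functions. Together with \eqref{Aapp}, this proves (i).

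\section{Proof of energy estimates}\label{sec:energy}

We prove Proposition \ref{prop:energy}. All functions in this section are admissible, and linear equations are solved backward with zero data at large times. Implicit constants depend on $k$, but \emph{not on $N$ or $T_1$}. We often use
\[
[cg]_k\les[t^\tau g]_k\quad\text{if }c=O_*(t^\tau),\qquad[g]_{k+1}\sim[g]_0+[t^{1/2}\p g]_k.
\]

\subsection{Estimates for the Dirac, transport and Maxwell parts}

\begin{lemma}\label{lem:basic}
Let $|\tau|\le3$, let $c=O_*(t^{-1})$ be a matrix, and let $N$ be large depending on $k$ and $c$. Then
\begin{align}
N[t^\tau w]_k&\les[t^{\tau+1}\cL w]_k,\label{enD}\\
N[t^\tau q]_k&\les[t^{\tau+1}(\p_t+v\cdot\nabla+c)q]_k.\label{enT}
\end{align}
The estimate \eqref{enT} also holds for the operators $\p_t$ and $\p_t-|D|$. If $f=(e,b)$ satisfies $\p_tb+\curl e=0$ and $\dv b=0$, then
\begin{equation}\label{enM}
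N[f]_k\les[t(\p_te-\curl b+v\dv e)]_k.
\end{equation}
\end{lemma}

\begin{proof}
Let $|g|_k^2=\sum_{|I|\le k}t^{|I|}\|\p^Ig(t)\|_{L^2}^2$. In each case we find an energy $\mathsf E(t)$, comparable to the square of this norm of the unknown, such that
\begin{equation}\label{gron}
-\mathsf E'\le Ct^{-1}\mathsf E+C\mathsf E^{1/2}|G|_k,
\end{equation}
where $G$ is the source. Multiply by $t^{2N+2\tau+1}$ and integrate by parts. The boundary term at $T_1$ has a favorable sign, so
\[
(2N+2\tau+1-C)\int_{T_1}^\infty t^{2N+2\tau}\mathsf E\,dt\le C\int_{T_1}^\infty t^{2N+2\tau+1}\mathsf E^{1/2}|G|_k\,dt.
\]
The claim then follows from the Cauchy-Schwarz inequality.

For the Dirac part, \eqref{cont} gives $\frac d{dt}\|w\|_{L^2}^2=2\re\int\bra{w,\cL w}$. We commute $\p^I$ with
\[
\gamma^{-1}\cL=\gamma^{-1}(\p_t+\wt\al\cdot\nabla)+\gamma^{-1}(\Gamma-i\omega)+2i\Pi_+.
\]
The last term is constant. By \eqref{coef}, the first derivatives of the principal coefficients are $O_*(t^{-1})$, and those of $\gamma^{-1}(\Gamma-i\omega)$ are $O_*(t^{-3/2})$. Hence $t^{|I|/2}\|[\p^I,\gamma^{-1}\cL]w\|_{L^2}\les t^{-1}|w|_k$ for $|I|\le k$, and \eqref{gron} holds with $\mathsf E=|w|_k^2$. The transport estimates are proved in the same way. The term $|D|$ has a favorable sign in \eqref{gron}.

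For the Maxwell part let $G=\p_te-\curl b+v\dv e$. With $J=\curl b-\p_te$, we have the energy and momentum identities
\begin{align*}
\tfrac12\p_t|f|^2+\dv(e\times b)&=-J\cdot e,\\
\p_t(e\times b)-\dv\big(e\otimes e+b\otimes b-\tfrac12|f|^2{\rm Id}\big)&=-(\dv e)e-J\times b.
\end{align*}
Since $G=v\dv e-J$, they imply
\[
\frac d{dt}\int\Big(\tfrac12|f|^2-v\cdot(e\times b)\Big)dx=\int G\cdot(e+v\times b)\,dx+O\big(\|\p v\|_{L^\infty}\|f\|_{L^2}^2\big).
\]
The integral on the left is comparable to $\|f\|_{L^2}^2$, because $|v|\le1/\sqrt2$. We apply this identity to $\p^If$, whose source is $\p^IG-[\p^I,v]\dv e$. As $\p v=O_*(t^{-1})$, we obtain \eqref{gron}.
\end{proof}

The identity $2i\gamma\Pi_+w=\cL w-(\cT_p-i\omega)w$ and \eqref{enD} give
\begin{equation}\label{small}
[\Pi_+w]_k+[t^{-1/2}w]_{k+1}\les[t^{1/2}\cL w]_{k+1}.
\end{equation}
By \eqref{offdiag}, each term of $\fj(w)$ contains $\Pi_+w$ or $\Pi_+u$. So \eqref{coef} gives
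\begin{equation}\label{relcur}
[t\,\fj(w)]_k\les[\Pi_+w]_k+[t^{-1/2}w]_k.
\end{equation}

\subsection{Decomposition of the gauge field}

\begin{lemma}\label{lem:gauge}
Let $a$ and $f$ be as in Proposition \ref{prop:energy}, and let $N$ be large depending on $k$. There are real one-forms $a^\sharp$ and $q=(q_0,\mathbf q)$, and a real function $\theta$, such that
\[
a+d\theta=a^\sharp+q,\qquad q_0+v\cdot\mathbf q=0,
\]
and
\[
[t^{-1/2}a^\sharp]_{k+1}+[t^{-1}q]_{k+2}+[t^{-2}\theta]_k+[t^{-1}a]_k\les[f]_k.
\]
\end{lemma}

\begin{proof}
The bound for $a$ follows from $\p_t\ba=-e$ and Lemma \ref{lem:basic}.

\emph{A gauge which gains a derivative.} Let $(\p_t-|D|)\theta_1=-|D|^{-1}\dv\ba$ and $a'=a+d\theta_1$. Then $[t^{-2}\theta_1]_k\les[t^{-1}a]_k$, and
\[
a_0'=-|D|^{-1}\dv\ba',\qquad\PP e=(|D|-\p_t)\PP\ba'.
\]
For any positive increasing weight $W(t)$, integration by parts gives
\[
\int_{T_1}^\infty W\|(|D|-\p_t)g\|_{L^2}^2dt\ge\int_{T_1}^\infty W\big(\||D|g\|_{L^2}^2+\|\p_tg\|_{L^2}^2\big)dt.
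\]
Applied to $g=\p^I\PP\ba'$, this controls $\p\PP\ba'$, and hence $\p a_0'$. The derivatives of $(1-\PP)\ba'$ are controlled directly by $e$ and $b$. Thus
\begin{equation}\label{gain}
[\p a']_k\les[f]_k.
\end{equation}

\emph{Splitting at the length $\sqrt t$.} Take $\vp\in C_c^\infty((0,1)^4)$ with integral one, and put
\[
a^\flat(t,x)=\int_{\R^4}a'\big((t,x)+\sqrt t\,z\big)\vp(z)\,dz,\qquad a^\sharp=a'-a^\flat.
\]
For $z\in[0,1]^4$, the map $(t,x)\mapsto(t,x)+\sqrt t\,z$ is injective, does not decrease $t$, and has Jacobian at least one. So composition with it does not increase $[\,\cdot\,]_0$, for any $N$. The fundamental theorem of calculus then gives $[t^{-1/2}a^\sharp]_0\les[\p a']_0$.

Furthermore, $\p a^\flat$ is a sum of averages of $\p a'$ of the same type, with coefficients $1$ or $t^{-1/2}$. Each further derivative can be placed on the kernel, where it gains $t^{-1/2}$. Hence $[\p a^\flat]_{k+2}\les[\p a']_0$. With \eqref{gain}, we conclude that
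\[
[t^{-1/2}a^\sharp]_{k+1}+[\p a^\flat]_{k+2}\les[f]_k.
\]

\emph{The gauge along the flow.} Let $V=(1,v)$. Solve $V^\mu\p_\mu\theta_2=-V^\mu a_\mu^\flat$, and put $q=a^\flat+d\theta_2$. Then $V^\mu q_\mu=0$. Differentiating this relation and using $dq=da^\flat$, we get
\[
V^\nu\p_\nu q_\mu+(\p_\mu V^\nu)q_\nu=V^\nu(\p_\nu a_\mu^\flat-\p_\mu a_\nu^\flat).
\]
By Lemma \ref{lem:basic},
\[
[t^{-1}q]_{k+2}\les[\p a^\flat]_{k+2},\qquad[t^{-2}\theta_2]_k\les[t^{-1}a^\flat]_k\les[\p a^\flat]_k.
\]
The lemma follows with $\theta=\theta_1+\theta_2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:energy}}
With $\theta$, $a^\sharp$ and $q$ from Lemma \ref{lem:gauge}, we have
\[
\cL(w+i\theta u)=i\wt{a^\sharp}u+i\wt qu+G_D+i\theta\cR_D,\qquad\fj(w+i\theta u)=\fj(w).
\]
Since $\wt q=\mathbf q\cdot(\wt\al-v)$, \eqref{offdiag} gives $\Pi_-\wt q\,\Pi_-=0$. We can therefore write $w+i\theta u=w_0+w_1+w_2$, where
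\begin{align*}
w_0&=\frac1{2\gamma}\Pi_+\wt qu,\\
\cL w_1&=i\wt{a^\sharp}u+i\Pi_-\wt q\,\Pi_+u-(\cT_p-i\omega)w_0,\\
\cL w_2&=G_D+i\theta\cR_D.
\end{align*}
By \eqref{coef} and Lemma \ref{lem:gauge}, $[w_0]_{k+2}\les[t^{-1}q]_{k+2}\les[f]_k$, and
\[
[t^{1/2}\cL w_1]_{k+1}\les[t^{-1/2}a^\sharp]_{k+1}+[t^{-1}q]_{k+1}+[w_0]_{k+2}\les[f]_k.
\]
By \eqref{enD} and the decay of $\cR_D$, we have $[w_2]_k\les[tG_D]_k+[t^{-2}\theta]_k$. Apply \eqref{relcur} to each of the three pieces, and use \eqref{small} for $w_1$. This gives
\[
[t\,\fj(w)]_k\les[f]_k+[tG_D]_k.
\]
Now \eqref{enM} yields
\[
N[f]_k\les[tG_M]_k+[t\,\fj(w)]_k\les[f]_k+[tG_D]_k+[tG_M]_k.
\]
The implicit constant does not depend on $N$, so the term $[f]_k$ is absorbed for large $N$. Finally, $[t^{-1}a]_k\les[f]_k$, and \eqref{enD} gives $[t^{-1}w]_k\les[t^{-1}a]_k+[G_D]_k$. \qed

\section{Proof of the existence of the approximate solution}\label{sec:app}

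We prove Proposition \ref{prop:app}.

\subsection{Expansion to all orders}
Let $\bar S$ be a radial function with $\nabla\bar S=\bar p$. Adding a function of $t$, we may assume that $g:=\p_t\bar S+\gamma(\bar p)-\cK\bar\rho$ vanishes at $x=0$. Since $\bar p$ is a gradient and $\cM\bar v=-\bar E$,
\[
\nabla g=\cM\bar p+\bar E=\cM(\bar p-\bar v).
\]
Now $\bar p-\bar v$ is a smooth function of $\bar v$ which vanishes to third order at $0$. Hence $\nabla g\in\cS^{-2,2}\cdot\cS^{0,-2}\subset\cS^{-2}$, and so $g\in\cS^{-2,1}\subset\cS^{-1}$. By Lemmas \ref{lem:T0} and \ref{lem:pot}, the errors of $(\bar S,\bar p,\bar u)$ satisfy
\[
\cE_1=g-(\cW-\cK)\bar\rho\in\cS^{-1},\quad\cE_2=-\cW(\bar\rho\bar v)\in\cS^{-1},\quad\cE_3=0,\quad\cE_4\in\cP^{-2/3}.
\]
So this state has radial order $\frac13$.

We apply Lemma \ref{lem:step}(ii) three times, then Lemma \ref{lem:spin}, and then Lemma \ref{lem:step}(i) indefinitely. The increments from the last stage are summed as in Borel's lemma: multiply the $l$-th increment by $1-\chi(t/T_l)$, with $T_l$ growing fast enough. The sum is a state $(S,p,u)$. For each $\sigma\ge\frac43$ in the sequence, it differs from the state of order $\sigma$ by an element of $\cS^{1/3-\sigma}\times\cS^{-\sigma}\times\cP^{-\sigma}$. Hence its four errors lie in $\cS^{-\infty}=\bigcap_\tau\cS^\tau$.

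Extend $u$ by zero, and put $A^\circ=(-\cW|u|^2,\cW j(p,u))$ on $[T,\infty)\times\R^3$. Then \eqref{Aapp} follows from \eqref{potglobal}. On $\Omega$,
\[
A^\circ+dS=(\cE_1-\gamma(p),\,p-\cE_2).
\]
We now redefine $p$, and define $\omega$, by \eqref{frame}. This changes $p$ by an element of $\cS^{-\infty}$, and it gives $\omega\in\cS^{-\infty}$ and $\cL u\in\cS_c^{-\infty}$. By \eqref{cont}, $\p_t|u|^2+\dv j\in\cS_c^{-\infty}$. By \eqref{potglobal}, $\Lambda=\p^\mu A_\mu^\circ$ and its derivatives are then $O((t+|x|)^{-\infty})$. Moreover,
\[
\dv E^\circ-|u|^2=-\p_t\Lambda,\qquad\cR_M+\nabla\Lambda\in\cS_c^{-\infty}.
\]
This proves (i) and (ii). These statements are not affected if $S$ is changed away from the tube.

The bounds (iii) hold on $\Omega$ for $T$ large. Indeed, $|u|\les t^{-1}$ and $|\p p|\les t^{-1}$ follow from \eqref{dust2}, the identity $\p_t\bar v=-\bar E-(\nabla\bar v)\bar v$, and the definition of a state. All the other bounds follow from \eqref{euler} with a power of $t$ to spare, since each derivative gains at least $t^{-2/3}$.

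\subsection{Extension of the phase}
It remains to extend $S$ to all $x$ in such a way that (iii) persists. Choose constants with $c_\infty(s_0)<c_1<c_2<c_\infty(s_0+2)$. By \eqref{kepler}, for large $T$ the set
\[
\Sigma=\{t\ge T,\ c_1t\le|x|\le c_2t\}
\]
lies in the part $\{s_0<|y|<s_0+2\}$ of $\Omega$, where $\lam\sim t$. In that part $\cM(t\bar v-x)=-t\bar E$ obeys the bounds of $\cS^{-1}$. Integrating from $T$, we see that $\bar v-x/t$ obeys them too. So do $A^\circ$ and $p-\bar p$.

Let $S_0=-(t^2-|x|^2)^{1/2}$. It follows that $d(S-S_0)$ obeys the bounds of $\cS^{-1}$ on $\Sigma$, and hence $|\p^I(S-S_0)|\les t^{\ve-|I|}$ there. Using a cutoff in $|x|/t$, we change $S$ within $\Sigma$ so that it equals $S_0$ near $|x|=c_2t$, and we continue it by $S_0$. Since $\p_tS_0+\gamma(\nabla S_0)=0$, for $c_1t\le|x|\le\frac34t$ we obtain
\[
|\p^I(p-\nabla S_0)|+|\p^I\omega|\les t^{-1-|I|+\ve}.
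\]
This gives (iii) for $|x|\le t/2+\sqrt t$.

To avoid the light cone we pass to $S_1=(|x|-2t)/\sqrt3$, which also solves $\p_tS_1+\gamma(\nabla S_1)=0$. It is tangent to $S_0$ along $|x|=t/2$. So, with $\ell=(|x|-t/2)/\sqrt t$, we have $S_0-S_1=\ell^2G(|x|/t)$ for a function $G$ which is smooth near $\frac12$. For $\ell\ge1$ we set
\[
S=S_1+\phi,\qquad\phi=\chi(\ell)\,\ell^2G(|x|/t).
\]
This agrees with $S_0$ to infinite order at $\ell=1$, and equals $S_1$ for $\ell\ge2$.

Let $\p_r$ be the radial derivative. Since $(\p_t+\frac12\p_r)\ell=-\ell/(2t)$, in the region $\ell\ge1$ we have $\phi=O_*(1)$ and $(\p_t+\frac12\p_r)\phi=O_*(t^{-1})$. Therefore $\p\nabla S=O_*(t^{-1})$, $|\nabla S|=1/\sqrt3+O(t^{-1/2})$, and
\[
(\p_tS)^2-|\nabla S|^2-1=-\tfrac4{\sqrt3}\big(\p_t+\tfrac12\p_r\big)\phi+(\p_t\phi)^2-(\p_r\phi)^2=O_*(t^{-1}).
\]
Hence $\p_tS+\gamma(\nabla S)=O_*(t^{-1})$. The remaining part of $\omega$ is
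\[
A_0^\circ+\gamma(\nabla S+\bA^\circ)-\gamma(\nabla S).
\]
By \eqref{Aapp} it is $O(t^{-1+\ve})$, and its first derivatives are $O_*(t^{-2+\ve})$. This proves (iii) everywhere. \qed

\section{Asymptotic behavior for the spinor field}\label{sec:asy}

Let $\psi$ be the spinor in \eqref{solution}, and let $\mathcal B_t=\{|x|\le Rt^{2/3}\}$.

\subsection{Proof of Theorem \ref{mainthm}(ii)}
By \eqref{core} and \eqref{dust2}, $\bar\rho\le\frac23t^{-2}$, with equality on $\mathcal B_t$. So the two displayed statements follow from \eqref{modulus}. The charge in $\mathcal B_t$ tends to $\frac23\cdot\frac{4\pi}3R^3=Q_0$.

By \eqref{modulus} and \eqref{kepler}, the velocity distribution converges to the image of $u_0^2\,dy$ under $y\mapsto c_\infty(|y|)\,y/|y|$. This map sends $\{|y|\le1\}$ to the origin, and it is a diffeomorphism of $\{|y|>1\}$ onto its image. This proves (ii).

\subsection{Proof of Theorem \ref{mainthm}(iii)}
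We first prove \eqref{fail1}. Put $\Psi=\Psi_b+\mathsf m(t,D)\psi_\infty$. This family is bounded in $L^2$. Translations do not change the modulus of the Fourier transform, so precompactness gives
\begin{equation}\label{equi}
\lim_{\delta\to0}\,\sup_t\|\mathbf 1_{|D|\le\delta}\Psi(t)\|_{L^2}=0.
\end{equation}
Take $\vp\in C_c^\infty(\{|x|<R\})$ with $0\le\vp\le1$, and let $g_t=\vp(x/t^{2/3})\psi(t)$. On $\mathcal B_t$ we have $\nabla S=p-\bA^\circ=O(t^{-1/3})$. Hence $\|\nabla g_t\|_{L^2}\to0$. From
\[
|(\Psi,g_t)_{L^2}|\le\|\mathbf 1_{|D|\le\delta}\Psi\|_{L^2}\|g_t\|_{L^2}+\delta^{-1}\|\Psi\|_{L^2}\|\nabla g_t\|_{L^2}
\]
and \eqref{equi}, we get $(\Psi,g_t)_{L^2}\to0$. On the other hand, $(\psi,g_t)_{L^2}\ge\|g_t\|_{L^2}^2$. Therefore
\[
\liminf_{t\to\infty}\|\psi-\Psi\|_{L^2}^2\ge\lim_{t\to\infty}\|g_t\|_{L^2}^2=\tfrac23\int\vp^2dx.
\]
Letting $\vp$ increase to the indicator function of the ball gives \eqref{fail1}.

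For \eqref{fail2}, we claim that $\|\Psi_f(t)\|_{L^2(\mathcal B_t)}\to0$. Write $U_\pm(t)=e^{\mp it\bra D+i\Theta_\pm(t,D)}$. By density we may assume that $\widehat{\psi_\pm}\in C_c^\infty(\R^3\setminus\{0\})$. Then $\psi_\pm=\sum_kv_k(D)h_k^\pm$ with $\widehat{h_k^\pm}\in C_c^\infty(\R^3\setminus\{0\})$. Since $x_k$ acts as $i\p_{\xi_k}$ on Fourier transforms, the assumption on $\Theta_\pm$ gives
\[
U_\pm(t)\psi_\pm=\pm\sum_{k=1}^3\frac{x_k}tU_\pm(t)h_k^\pm+o(1)\qquad\text{in }L^2.
\]
The claim follows, because $x/t\to0$ uniformly on $\mathcal B_t$.

Given $\delta>0$, precompactness provides a radius $L$ such that $\|\Psi_b(t)\|_{L^2(\mathcal B_t')}\le\delta$ for all $t$, where
\[
\mathcal B_t'=\mathcal B_t\setminus\bigcup_l\{|x-x_l(t)|\le L\}.
\]
The removed set has bounded volume, and $\|\psi(t)\|_{L^\infty}\to0$. So $\|\psi(t)\|_{L^2(\mathcal B_t')}^2\to Q_0$, and
\[
\liminf_{t\to\infty}\|e^{i\vartheta}\psi-\Psi_b-\Psi_f\|_{L^2}\ge\sqrt{Q_0}-\delta.
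\]
Letting $\delta\to0$ gives \eqref{fail2}, and Theorem \ref{mainthm} is proved. \qed

\end{document}
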